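\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Kas}{\mathcal{K}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sw}{Sw}

\title{A proof of the exceptional APN conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
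\subjclass[2020]{Primary 11T06; Secondary 11T71, 14G15}
\keywords{Almost perfect nonlinear functions, exceptional polynomials,
polynomial decomposition, Newton polygons}

\begin{document}

\begin{abstract}
Aubry, McGuire and Rodier conjectured that a polynomial over $\F_{2^n}$
which is almost perfect nonlinear on infinitely many extension fields is
equivalent to a Gold or a Kasami--Welch monomial. We prove this in all
degrees. The equivalence is an identity of polynomials, and it holds for
every almost perfect nonlinear polynomial of degree $d$ on $\F_{2^n}$
once $2^n\ge8d^{13/3}$. The proof treats the direction of the derivative
$f(x+a)+f(x)$ as a variable. As the direction degenerates, the roots of
the derivative separate into clusters. We show that suitable clusters
come from decompositions of the derivative, and that these decompositions
are rigid.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

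A polynomial $f$ is \emph{almost perfect nonlinear} (APN) on a field of
characteristic two if, for every $a\ne0$ in the field, the derivative
\[
 F_a(x)=f(x+a)+f(x)
\]
takes no value more than twice. A polynomial in $\F_{2^n}[x]$ is
\emph{exceptional APN} if it is APN on infinitely many finite extensions
of $\F_{2^n}$. The \emph{Gold numbers} are the integers $g=2^k+1$ with
$k\ge1$, and the \emph{Kasami--Welch numbers} are the integers
$g=4^k-2^k+1$ with $k\ge2$. In both cases $x^g$ is APN on $\F_{2^n}$ when
$\gcd(k,n)=1$. Aubry, McGuire and Rodier \cite{AMR} conjectured that, up
to CCZ equivalence, there are no other exceptional APN polynomials.

\begin{theorem}\label{thm:main}
A polynomial $f\in\F_{2^n}[x]$ is exceptional APN if and only if
\begin{equation}\label{eq:form}
 f(x)=L_1\bigl((L_2(x)+c)^g\bigr)+L_3(x)+c',
\end{equation}
where $g$ is a Gold or Kasami--Welch number with $\gcd(k,n)=1$, the
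constants $c,c'$ lie in $\F_{2^n}$, the $L_i\in\F_{2^n}[x]$ are additive,
and $L_1,L_2$ permute $\F_{2^n}$.
\end{theorem}

By \eqref{eq:form}, $f$ is extended-affine equivalent to $x^g$, and hence
CCZ equivalent to it. This proves the conjecture. A single large field
already forces the same conclusion.

\begin{theorem}\label{thm:quant}
If $f\in\F_{2^n}[x]$ has degree $d\ge1$, is APN on $\F_{2^n}$, and
$2^n\ge8d^{13/3}$, then $f$ has the form \eqref{eq:form}.
\end{theorem}

Our use of decompositions is in the spirit of the work of Bartoli and Giannoni \cite{BG} on the
weak cylinder conjecture. They turn an injectivity condition, imposed on a
whole family of restrictions, into a statement about compositional
factors. They then make the direction an indeterminate and show that such
a decomposition can persist only for very special polynomials. We also
study compositional factors, for the family $F_a$. Their rigidity lemma differentiates with
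respect to the direction and needs the characteristic to exceed the
degree. In characteristic two we instead let the direction tend to
infinity, to zero, or to a root of the leading coefficient of $F_a$.

After removing additive factors on both sides, write $\deg f=2^eg$ with
$g$ odd. We first show that $g$ is a Gold or Kasami--Welch number, that
$\deg f'$ divides $\deg_xF_a$, and that equality of these two degrees
forces $e=0$. If $g$ is a Gold number, all compositional factors of $F_a$
turn out to be affine, so that $f$ is quadratic; the equality then follows
from the product formula. If $g$ is a Kasami--Welch number, we construct a
left factor of $F_a$ with many critical points, and this gives the
equality. Finally we exclude lower terms when $e=0$.

For monomials the conjecture is a theorem of Hernando and McGuire
\cite{HM}, completing \cite{JW,JMW,Jedlicka}; we use their result. Aubry,
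McGuire and Rodier \cite{AMR} treated the odd degrees which are not Gold
or Kasami--Welch numbers, and the degrees $2g$ when $f$ has a term of odd
degree. Rodier \cite{Rodier} and Caullery \cite{Caullery20,Caullery}
treated the degrees $4g$ under conditions on $g$, and classified the
degrees $12$ and $20$. Gold and Kasami--Welch degrees were studied under
restrictions on the lower terms in \cite{AMR,RodierK,DJGold,DJKasami}.
Agrinsoni, Janwa and Delgado \cite{AJD25} then settled the degrees
$2^k+1$. Their recent account \cite{AJD26} reports partial results for
Kasami--Welch degrees and for even degrees. Theorem~\ref{thm:main} has no
restriction on the degree or on the lower terms. The main difficulty lies
in the degrees divisible by four, where the curve at infinity used in
\cite{AMR} has no reduced component.

The translation between components of a fibre product and orbits of a
monodromy group is standard for exceptional polynomials; see \cite{FGS}.
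Zieve \cite{Zieve} used decompositions of derivatives to classify planar
monomials of small degree. Our proof depends on the classification of
finite simple groups through one theorem of Guralnick \cite{Guralnick}.

Section~\ref{sec:moving} sets up the moving direction, and
Section~\ref{sec:local} collects the local tools.
Section~\ref{sec:polygon} determines the possible degrees.
Sections~\ref{sec:gold} and~\ref{sec:quadratic} treat the Gold case, and
Section~\ref{sec:kasami} the Kasami--Welch case. The two theorems are
deduced in Section~\ref{sec:proof}.

\medskip\noindent\textbf{Conventions.}
A polynomial is \emph{additive} if its exponents are powers of two,
\emph{affine} if it is additive up to a constant, and \emph{quadratic} if
its exponents have binary weight two. The adjoint of $A=\sum a_ju^{2^j}$
is $A^*(\alpha)=\sum(\alpha a_j)^{2^{-j}}$. Over a perfect field,
\begin{equation}\label{eq:adjoint}
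 \alpha A(u)=U(u)^2+U(u)+A^*(\alpha)u
\end{equation}
for a unique additive $U$. We write $P^{[m]}$ for the $m$-th Hasse
derivative. By Lucas' theorem, if the binary digits of $m'$ are among
those of $m$, then
\begin{equation}\label{eq:lucas}
 \deg P^{[m]}+m\le\deg P^{[m']}+m' .
\end{equation}
The $2$-adic valuation of $\mathbb Q$ is $v_2$.

\section{Derivatives in a moving direction}\label{sec:moving}

Let $f\in\F_{2^n}[x]$ be non-affine. On the space $x_1+x_2+x_3+x_4=0$ put
\[
 \Phi_f=f(x_1)+f(x_2)+f(x_3)+f(x_4),
\]
and let $X_f$ be the surface $\Phi_f=0$. Components are taken over the
algebraic closure. The three planes $x_1=x_i$ are the \emph{trivial}
components, and $f$ is APN on a field exactly when all points of $X_f$ over
that field lie on them. Until Section~\ref{sec:proof} we assume that
\begin{equation}\label{eq:H}
 \text{no nontrivial component of $X_f$ is defined over $\F_{2^n}$.}
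\end{equation}

Fix a prime larger than $\deg f$, and let $\F$ be the union of the
extensions of $\F_{2^n}$ whose degree is a power of that prime. Let
$\sigma$ be a topological generator of $\mathrm{Gal}(\Fb/\F)$. An object
fixed by $\sigma$ is called \emph{rational}. Since $X_f$ has at most
$\deg f$ components, no nontrivial one is rational. Injective polynomial
maps of $\F$ are bijective. By the Lang--Weil estimate, the $\F$-points of
an absolutely irreducible variety over $\F$ are dense.

Let $K$ be the field of Hahn series in $1/T$ with real exponents and
coefficients in $\F$, with $|T|>1$. It is perfect, spherically complete and
regular over $\F$.

Suppose that $f'$ is nonconstant, and let $a,t$ be indeterminates. Let
$\Omega$ be the set of roots of the separable polynomial $F_a(x)+t$, and
$M$ its Galois group over $\Fb(a,t)$. For $x,y\in\Omega$, the point
$(x,x+a,y,y+a)$ is generic on a component of $X_f$, which we call the
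\emph{colour} of $(x,y)$. The colour classes are the orbits of $M$ on
$\Omega^2$, and the colour is trivial exactly when $y\in\{x,x+a\}$.

\begin{lemma}\label{lem:apn}
The polynomial $f$ is APN on $\F$. Every polynomial over $\F$ which is APN
on $\F$ is APN on $K$.
\end{lemma}

\begin{proof}
After deleting affine terms and extracting square roots, we may assume that
$f'$ is nonconstant. Let $\F_{2^n}\subseteq\F_Q\subset\F$. An automorphism
of the splitting field which fixes $a,t$ and induces the $Q$-th power on
$\Fb$ has at most two fixed points in $\Omega$, since the colour of a pair
of fixed points is defined over $\F_Q$.

Let $a_0\in\F_Q^*$ and $t_0\in\F_Q$. Then $F_{a_0}$ is nonconstant, as
otherwise $x_1+x_2=a_0$ would be a rational component. By Zariski's main
theorem, the solutions in $\F_Q$ of $F_{a_0}(x)=t_0$ give distinct
$\F_Q$-points above $(a_0,t_0)$ on the normalisation of the $(a,t)$-plane
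in $\F_Q(a,x)$. Such points correspond to the orbits on $\Omega$ of an
inertia group $I$ which are stable under a Frobenius element $\gamma$. The
number of these orbits is the average number of fixed points on $\gamma I$,
hence at most two.

The locus over $\F$ of a $K$-point is absolutely irreducible, so it has
dense $\F$-points. This gives the second assertion.
\end{proof}

\begin{definition}\label{def:reduced}
A nonzero polynomial $f$ is \emph{reduced} if
\begin{enumerate}
\item[(R1)] $f=\sum_mA_m(x^m)$, with $m\ge3$ odd and $A_m$ additive;
\item[(R2)] the $A_m$ have no common additive left factor of degree $>1$;
\item[(R3)] $F_\kappa$ is nonconstant for every $\kappa\in\Fb^{\,*}$.
\end{enumerate}
\end{definition}

The Euclidean algorithm for additive polynomials turns (R2) into an
identity $\sum A_m\circ B_m=x$. Hence $f'$ is nonconstant, and the $A_m^*$
have no common nonzero root.

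\begin{lemma}\label{lem:reduce}
Up to an affine summand, $f=L_1\circ\tilde f\circ L_2$ over $\F_{2^n}$,
where $L_1,L_2$ are additive and $\tilde f$ is reduced and APN on $\F$.
\end{lemma}

\begin{proof}
We use induction on the degree. Deleting the affine terms gives (R1), and a
common left factor can be removed. The $\kappa$ for which $F_\kappa$ is
constant form a finite Galois-stable group, on which this constant is an
additive function of $\kappa$. Interpolate it by an additive polynomial $A$
of least degree. Then $f+A$ is invariant under the group, so it is a
polynomial in $\prod(x+\kappa)$. This additive polynomial has no root in
$\F^*$, and therefore permutes $\F$. Each of these operations preserves the
APN property on $\F$.
\end{proof}

The next lemma is our source of rational components. Its second part is the
overlap argument from the modular decomposition of graphs \cite{Gallai}.
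Here $M$ is any finite permutation group on a set $\Omega$, normalised by a
permutation $\sigma$, and colours are the orbits of $M$ on $\Omega^2$.

\begin{lemma}\label{lem:cut}
Let $C\subseteq\Omega$ be stable under an element of $\sigma M$, and
suppose that the stabiliser of $C$ in $M$ is transitive on $C$.
\begin{enumerate}
\item[\textup{(i)}] If $C=C_1\sqcup C_2$ with both parts nonempty, and
$C_1\times C_2$ has one colour, then this colour is rational.
\item[\textup{(ii)}] If $C\times\{y\}$ has one colour for every $y\notin C$,
then either $C$ is a block of $M$ or one of these colours is rational.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $\gamma\in\sigma M$ stabilising $C$ such that the smaller part
meets its image under $\gamma$. Then the other part meets its image too, so
$\gamma$ fixes the colour.

(ii) Suppose that a translate $C'\ne C$ meets $C$, and take
$y\in C'\setminus C$. For $x\in C\setminus C'$ and $z\in C\cap C'$, the
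hypothesis for $C'$ shows that $(x,z)$ has the colour of $(x,y)$. This does
not depend on $x$, so (i) applies.
\end{proof}

\section{Reductions on discs}\label{sec:local}

For a nonzero analytic function $P$ on a closed polydisc, $\|P\|$ denotes
the Gauss norm. The \emph{reduction} $\bar P$ is obtained by rescaling the
polydisc and $P$ to norm one and passing to the residue field. Reduction is
multiplicative. In one variable, the number of zeros of $P$ in a residue
class is the multiplicity of the corresponding root of $\bar P$.

For a nonconstant $G\in K[u]$, the \emph{increment} of $G$ on a closed disc
with centre $u_0\in K$ is the reduction of $G(u_0+u)+G(u_0)$. The first
half of the following proof is the usual ultrametric form of Hensel's
lemma; compare \cite{Kuhlmann}.

\begin{lemma}\label{lem:lift}
Let $G\in K[u]$ be injective on a disc of $K$, and suppose that its
increments on all closed subdiscs are additive. Then these increments
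permute $\F$. Moreover $G$ maps each open subdisc $|u+u_0|<\rho$ onto the
open disc about $G(u_0)$ of radius $\max_{m\ge1}|G^{[m]}(u_0)|\rho^m$.
\end{lemma}

\begin{proof}
Consider first an open subdisc on which all increments are injective, hence
bijective. On it, $|G(u)+G(u')|$ is the norm of $G+G(u)$ on the smallest
disc containing $u,u'$. For $t$ in the asserted image, the nonempty sets
$\{u:|G(u)+t|\le s\}$ therefore form a chain of discs. They have a common
point $u_1$, at which $|G+t|$ is minimal. If $G(u_1)\ne t$, surjectivity of
a suitable increment at $u_1$ gives a smaller value. So $G(u_1)=t$.

Now suppose that some increment is not injective, and choose one of least
degree. The increments inside its residue classes have degree at most its
inseparable degree, so they are injective. By the first paragraph, two of
the residue classes have the same image, a contradiction.
\end{proof}

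In the rest of this section $\KK$ is a complete algebraically closed valued
field of characteristic two.

\begin{lemma}\label{lem:density}
Let $\Phi$ be analytic on a closed polydisc $\DD$ over $\KK$ centred at
$0$, with $\Phi(0)=0$. Let $\ell$ be a coordinate axis on which $\bar\Phi$
is not identically zero, and let $P$ be an analytic factor of $\Phi$.
\begin{enumerate}
\item[\textup{(i)}] If the zero set of $\bar\Phi$ is irreducible, then $P$
accounts for the same proportion of the zeros of $\Phi$ in every residue
class of $\ell$ which contains such zeros.
\item[\textup{(ii)}] Suppose that $\alpha\Phi=U^2+U+G$, where $\alpha\ne0$,
$U(0)=0$, $\|G\|=1$ and $\bar G$ is linear, and that the variety
$\bar\Phi=z^2+z+\bar G=0$ is irreducible. On the open polydisc let $z$ be
the solution of $z^2+z=G$ with $|z|<1$. There $P=P_0P_1$ with $P_\epsilon$
dividing $U+z+\epsilon$, and $P_0,P_1$ have equally many zeros on $\ell$.
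\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $\bar P$ and $\bar\Phi$ are powers of one irreducible polynomial.

In (ii), the cover $z^2+z=G$ of $\DD$ is again a polydisc, with $z$
replacing a variable which occurs in $\bar G$. Its Tate algebra is
factorial, and $\alpha\Phi=(U+z)(U+z+1)$ in it. This gives $P=P_0P_1$, and
$z\mapsto z+1$ interchanges the two factors up to units. Their reductions
are powers of one irreducible polynomial, so they are proportional. The
numbers of zeros in question are the orders of these reductions at the
origin along the lift of $\ell$.
\end{proof}

Let $A\ne0$ be additive, and let $W$ and $W^*$ be the groups of roots of
$A$ and $A^*$. For $\alpha\in W^*$ and $w\in W$ put
$\langle\alpha,w\rangle=U(w)\in\F_2$, with $U$ as in \eqref{eq:adjoint}.
This pairing of Elkies and Poonen is perfect and Galois equivariant
\cite{Poonen}.

\begin{lemma}\label{lem:dual}
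\textup{(i)} Let $\|A\|_\rho$ be the norm of $A$ on $|u|\le\rho$. Then
$\alpha\in W^*$ annihilates $\{w\in W:|w|<\rho\}$ if and only if
$|\alpha|\,\|A\|_\rho\le1$.

\textup{(ii)} Let $G_1,\dots,G_r$ be additive polynomials in several
variables over an algebraically closed field. If no combination
$\sum\alpha_iG_i$ with $(\alpha_i)\ne0$ has the form $U^2+U$ with $U$
additive, then their common zero set is irreducible.
\end{lemma}

\begin{proof}
(i) If $|\alpha|\,\|A\|_\rho\le1$, then $\|U\|_\rho\le1$, so $|U(w)|<1$ and
$U(w)=0$ for $w\in W$ with $|w|<\rho$. Let $u^{2^j}$ be the lowest term of
$A$ which attains $\|A\|_\rho$. By the Newton polygons of $A$ and $A^*$, the
index of $\{|w|<\rho\}$ in $W$ and the number of these $\alpha$ both equal
$2^{-j}\deg A$. So these $\alpha$ form the whole annihilator.

(ii) If the kernel of $(G_i)$ is disconnected, it has a closed subgroup of
index two. The quotient by this subgroup is a separable isogeny of degree
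two onto the image of $(G_i)$. Such an isogeny is the pullback of
$z\mapsto z^2+z$ by an additive function, which by \eqref{eq:adjoint} can be
taken to be a nonzero linear form.
\end{proof}

\section{The Newton polygon of the derivative}\label{sec:polygon}

In Sections~\ref{sec:polygon}--\ref{sec:kasami}, $f$ is reduced and APN on
$\F$. Thus it is APN on $K$, and no nontrivial component of $X_f$ is
rational. Write
\[
 d=\deg f=2^eg\quad(g\ge3\text{ odd}),\qquad D=d-2^e,\qquad f_j=f^{[2^j]}.
\]
By (R1), $f_j(0)=0$. If $f_j\ne0$, let $c_jx^{d_j}$ be its leading term. In
particular $d_0=\deg f'$ and $d_e=D$. For $\beta>-1$ put
\[
 \omega(\beta)=\max_j\,(d_j-2^j\beta),\qquad
 E_\beta(x,u)=\sum_{j\in J_\beta}c_jx^{d_j}u^{2^j},
\]
where $J_\beta$ is the set of indices attaining the maximum. By
\eqref{eq:lucas}, if $|x|>1$, then on the disc $|u|\le|x|^{-\beta}$ we have
\begin{equation}\label{eq:edge}
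 f(x+u)+f(x)=E_\beta(x,u)+\text{terms of norm less than }|x|^{\omega(\beta)}.
\end{equation}
As $\beta$ increases from $-1$ to $\infty$, the elements of $J_\beta$
decrease from $e$ to $0$. We call $\beta$ a \emph{break} if
$|J_\beta|\ge2$. The least and greatest elements of the sets $J_\beta$ are
the \emph{vertices}. The function $\omega$ is strictly decreasing and
vanishes at
\[
 N=\max_j\,d_j/2^j .
\]
Here $N+1$ is the largest $m$ with $A_m\ne0$, and
$A_{N+1}(z)=\sum_{j\in J_N}c_jz^{2^j}$.

Call a pair $\xi,\eta\in\F^*$ \emph{general} if $\xi^{d_j}\ne\eta^{d_j}$
whenever $f_j\ne0$.

\begin{lemma}\label{lem:general}
For a general pair, $u\mapsto E_\beta(\xi,u)+E_\beta(\eta,u)$ permutes $\F$
for every $\beta>-1$. Moreover $G(u)=f(\xi T+u)+f(\eta T+u)$ maps the disc
$|u|<|T|$ of $K$ onto an open disc of radius $|T|^d$.
\end{lemma}

\begin{proof}
The APN property makes $G$ injective on this disc, since
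$|(\xi+\eta)T|=|T|$. By \eqref{eq:edge} its increments are the stated
additive polynomials. Apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{proposition}\label{prop:top}
The integer $g$ is a Gold or Kasami--Welch number, and its parameter $k$
satisfies $\F\cap\F_{2^k}=\F_2$.
\end{proposition}

\begin{proof}
Suppose that the cone $X_{x^g}$ has a nontrivial rational component. Some
ratio of coordinates, say $x_1/x_2$, is nonconstant on it. So it has an
$\F$-point $(\xi_i)$ with distinct coordinates and with $\xi_1,\xi_2$
general. Since $|\sum f(\xi_iT)|<|T|^d$, Lemma~\ref{lem:general} gives a
point $(\xi_1T+u,\xi_2T+u,\xi_3T,\xi_4T)$ of $X_f(K)$ with distinct
coordinates. This is impossible.

Hernando and McGuire \cite{HM} proved that, if an odd $g\ge3$ is not a Gold
or Kasami--Welch number, then $X_{x^g}$ has a nontrivial component defined
over $\F_2$. This gives the first assertion. For Gold and Kasami--Welch
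numbers, each $\zeta\in\F_{2^k}\setminus\F_2$ gives a nontrivial component
defined over $\F_2(\zeta)$: the plane $x_1+x_3=\zeta(x_1+x_2)$, or the cone
over the curve \eqref{eq:kasami}. This gives the second.
\end{proof}

\begin{proposition}\label{prop:divides}
There is no break in $(-1,0)$. We have $\deg_xF_a=D$, and $d_j$ divides $D$
for every vertex $j$. In particular $d_0\mid D$.
\end{proposition}

\begin{proof}
Let $\beta\ne0$ be a break, $j_0=\min J_\beta$ and $P(x)=E_\beta(x,1)$. We
claim that the lowest exponent of $P$ divides its degree. Write
$P=P_0^{2^s}$ with $P_0'\ne0$.

Since $P=x^{\omega(\beta)}\sum_{j\in J_\beta}c_j(x^\beta)^{2^j}$, every
nonzero root of $P$ has multiplicity $2^\tau$, where $\tau=v_2(\beta)+j_0$.
The exponents of $P$ are congruent modulo $2^\tau$. If they are divisible
by $2^\tau$, the nonzero roots of $P_0$ are simple. Otherwise they have the
same $2$-adic valuation, and $0$ is a root of $P_0$ of odd multiplicity. In
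both cases the multiplicity of $0$ is prime to those of the other roots.

Let $C$ be the set of roots of $P_0(x)+t$ which tend to $0$ with $t$. It is
an orbit of the inertia group at $t=0$, of length prime to the lengths of
the other orbits. Hence $C\times\{y\}$ has one colour, for the monodromy
group of $P_0$, whenever $y\notin C$. On the corresponding component of
$P_0(x)=P_0(y)$ the ratio $x/y$ is nonconstant. If this component were
rational, it would contain a general pair, against
Lemma~\ref{lem:general}. By Lemma~\ref{lem:cut}(ii), $C$ is a block, and the
claim follows.

If $\beta<0$, then every $j\in J_\beta$ satisfies $j\le e$, and hence
$2d/3\le D\le d_j<d$. This contradicts the claim. Thus $\max d_j=D$, and
$\deg_xF_a=D$ by \eqref{eq:lucas}. Applying the claim at the successive
positive breaks gives the divisibility.
\end{proof}

\begin{proposition}\label{prop:odd}
If $d_0=D$, then $e=0$.
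\end{proposition}

\begin{proof}
The coefficient of $x^D$ in $F_a$ is $c(a)=\sum_{j\in J_0}c_ja^{2^j}$. It is
separable of degree $2^e$. If $e>0$, let $\kappa\ne0$ be a root, and extend
the $(a+\kappa)$-adic valuation to the splitting field. Let $C_1$ and $C_2$
be the sets of bounded and unbounded elements of $\Omega$. Both are
nonempty, by (R3) and because $c(\kappa)=0$.

In the coordinates $a,x,w=1/y$, the equation $F_a(x)=F_a(y)$ takes the form
$c(a)+w(\cdots)=0$. This surface is smooth along the line $a=\kappa$,
$w=0$, so only one component meets that line. Every pair in $C_1\times C_2$
specialises to a point of the line. So $C_1\times C_2$ has one colour,
which is nontrivial. This contradicts Lemma~\ref{lem:cut}(i).
\end{proof}

\begin{lemma}\label{lem:derivative}
The diagonal is the only rational component of the curve $f'(x)=f'(y)$.
Consequently $f'$ is injective on $K\setminus\F$.
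\end{lemma}

\begin{proof}
Otherwise choose distinct $x,y\in\F$ with $f'(x)=f'(y)$, such that no
nonzero Hasse derivative of $f$ vanishes at $x$ or $y$. By (R3), the
polynomial $f(x+u)+f(x)+f(y+u)+f(y)$ is nonzero; let $m\ge2$ be its order
at $u=0$. Let $m_0$ be the least positive integer, not a power of two, with
$f^{[m_0]}\ne0$. It has binary weight two by \eqref{eq:lucas}.

Suppose that $m<m_0$, so that $m$ is a power of two. Let
$\varepsilon=\lambda/T$ with $\lambda\in\F^*$. The polynomial
$G(u)=f(x+u)+f(y+\varepsilon+u)$ is injective on $|u|<1$. Its increments
there have degree at most $m$, so they are additive. For $2^j<m$ its
coefficient of $u^{2^j}$ is $f_j(y+\varepsilon)+f_j(y)$. When $f_j\ne0$, as
for $j=0$, this has a leading term $\gamma_j\varepsilon^{s_j}$ with $s_j$ a
power of two. The numbers $s_j/(m-2^j)$ are distinct, since their odd parts
are. So one increment is a binomial
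$\gamma u^m+\gamma_j\lambda^{s_j}u^{2^j}$. For a suitable $\lambda$ it
vanishes at $1$, against Lemma~\ref{lem:lift}.

Suppose that $m\ge m_0$. Put $b=1/T$, $\gamma_x=f^{[m_0]}(x)$,
$\gamma_y=f^{[m_0]}(y)$ and $E(z)=(z+1)^{m_0}+z^{m_0}+1$, an additive
binomial. For $|z|\le1$,
\[
 F_b(x+bz)=F_b(x)+b^{m_0}\bigl(\gamma_xE(z)+o(1)\bigr),
\]
and likewise at $y$. Also $F_b(x)+F_b(y)=b^{m_0}(\gamma_x+\gamma_y+o(1))$.
On each residue class of $z$, the map $F_b$ is injective and has increments
of degree less than $m_0$. By Lemma~\ref{lem:lift} it maps the class onto an
open disc of radius $|b|^{m_0}$. The APN property now shows that $0,1$ are
the only roots of $E$ in $\F$, and that
\[
 \gamma_x+\gamma_y\notin\gamma_xE(\F)+\gamma_yE(\F).
\]
In particular $\gamma_x\ne\gamma_y$. On a finite subfield containing these
two elements, the image of $E$ is the kernel of the trace. Its multiples by
$\gamma_x$ and $\gamma_y$ are distinct hyperplanes, whose sum is the whole
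subfield. This is a contradiction.
\end{proof}

\section{Compositional factors in the Gold case}\label{sec:gold}

We use two known results.

\begin{itemize}
\item[(G)] (Guralnick \cite{Guralnick}) A proper subgroup of index a power
of two in a nonabelian finite simple group is a point stabiliser in the
alternating group of degree $2^s\ge8$, or in $\PSL_2(r)$ acting on the
projective line, where $r=2^s-1\ge7$ is prime.
\item[(S)] (Grothendieck--Ogg--Shafarevich; see
\cite[Chapters~1--2]{Katz}) A representation $\rho$ with finite image of the
fundamental group of a smooth curve $Z$ over an algebraically closed field
has Euler characteristic
$\chi_c(Z,\rho)=\chi_c(Z)\dim\rho-\sum\Sw(\rho)$. The sum is over the points
at infinity.
\end{itemize}

\begin{proposition}\label{prop:quadratic}
If $g$ is a Gold number, then $f$ is quadratic.
\end{proposition}

\begin{proof}
Here $D$ is a power of two, and so is $d_0$. Let $\EE$ be the perfect
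closure of $\F(a)$. Write $F_a=\Lambda\circ P$ over $\EE$, with $\Lambda$
affine of maximal degree. If $\deg P=1$, then $F_a$ is affine in $x$, which
means that $f$ is quadratic. Suppose that $\deg P>1$.

\emph{Step 1: a left factor of $P$.} Let $\Gamma$ be the arithmetic
monodromy group of $P$ over $\EE$. Choose $\Gamma_0$ maximal among the
intransitive normal subgroups of $\Gamma$ contained in the geometric
monodromy group. Its orbits give a decomposition $P=H\circ P_1$ over $\EE$
with $\deg H>1$. Let $\Gamma_H$ and $M_H$ be the arithmetic and geometric
groups of $H$, and let $S\le M_H$ be a minimal normal subgroup of
$\Gamma_H$. By maximality, $S$ is transitive.

Let $\gamma\in\Gamma$ come from an automorphism inducing $\sigma$ on $\Fb$.
It fixes at most two roots, because a pair of fixed roots has a rational
colour. Averaging over $\gamma\Gamma_0$ shows that it stabilises at most
two orbits of $\Gamma_0$. So every element of the coset $\gamma M_H$ has at
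most two fixed points.

If $S$ is abelian, it is a regular elementary abelian $2$-group, and
$\Gamma_H$ is an irreducible affine group. Otherwise $S$ is a product of $s$
simple groups. A point stabiliser meets each of them in a proper subgroup
of index a power of two, which is self-normalising by (G). So the
stabiliser is the product of these subgroups, and $\Gamma_H$ lies in a
wreath product with its product action. If the factors were alternating,
$\gamma S$ would contain an element with at least six fixed points. Hence
$S=\PSL_2(r)^s$ and $\Gamma_H\le\PGL_2(r)\wr\mathrm{Sym}(s)$.

In both cases a nonidentity element moves at least half of the points, and
at least three quarters if its order is odd.

\emph{Step 2: $H$ has no finite branch point.} Suppose that $t_0$ is one.
If its inertia group has even order, the wildly ramified points above $t_0$
account for at least half of $\deg H$. If the order is odd, the points of
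index at least three account for at least three quarters. Either way, at
least $\frac12\deg H$ zeros of $H'$ lie above $t_0$, counted with
multiplicity. So $t_0$ is the only finite branch point, and $t_0\in\EE$.

Embed $\EE$ in $K$ by $a=T$. We obtain $x\in\overline K$ with
\[
 f'(x+a)=f'(x),\qquad F_a(x)\in K .
\]
As $d_0$ is a power of two, the first equation forces $|x|>|a|$. Since
there is no break in $(-1,0)$, it follows that
$F_a(x)=c_ex^Da^{2^e}(1+o(1))$. The field $K$ is perfect, so
$x=x_0(1+o(1))$ with $x_0\in K$. On the open disc of radius $|x_0|$ about
$x_0$, the polynomial $f'$ is injective by Lemma~\ref{lem:derivative}. By
\eqref{eq:lucas} its increments are additive and depend only on the radius
and on the leading term of the centre. The increment of radius $|a|$
therefore vanishes at $1$, because $f'(x+a)=f'(x)$. This contradicts
Lemma~\ref{lem:lift}.

\emph{Step 3: $H$ is affine.} Now $H\colon\AAA^1\to\AAA^1$ is \'etale. Let
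$I$ be an inertia group at infinity and $I_1$ its wild subgroup. Both are
transitive, as $\deg H$ is a power of two. Let $\rho$ be a nonzero summand of
the permutation representation without invariant vectors. The trivial
summand accounts for all the cohomology of $\AAA^1$, so
$\chi_c(\AAA^1,\rho)=0$. Suppose that $\rho$ is induced from a
representation $\rho_1$ on a connected \'etale cover $Z$ of $\AAA^1$. As
$\rho$ has no $I_1$-invariants, $\rho_1$ has no wild inertia invariants at
infinity. By (S), $\chi_c(Z)>0$. Hence
\begin{equation}\label{eq:swan}
 Z\simeq\AAA^1,\qquad\Sw(\rho_1)=\dim\rho_1 .
\end{equation}

Suppose that $S=\PSL_2(r)^s$. Apply this to the $r$-dimensional
representation $\rho_1$ of the stabiliser of the first factor. The image of
wild inertia in $\PGL_2(r)$ is transitive, so it is cyclic or dihedral of
order at least eight. Its normaliser lies in a dihedral group of order
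$2(r+1)$. So the whole inertia image is a $2$-group, and its first upper
ramification jump is a positive integer. By \eqref{eq:swan}, $1$ is the only
jump. The group is then elementary abelian, a contradiction.

Thus $S$ is abelian. Choose a nontrivial character of $S$ fixed by $I_1$.
The sum of the eigenspaces in its $M_H$-orbit is induced from its
stabiliser. By \eqref{eq:swan}, $I$ is transitive on this orbit, so $I_1$
fixes the orbit pointwise. Then $Z\to\AAA^1$ is tame and \'etale, hence
trivial. So $M_H$ fixes a nontrivial character of $S$, and by
irreducibility it fixes all of them. Therefore $M_H=S$. Thus $H$ is the
quotient of $\AAA^1$ by a group of translations, and is affine. This
contradicts the choice of $\Lambda$.
\end{proof}

\section{Quadratic polynomials}\label{sec:quadratic}

Let $f$ be quadratic, so that $g=2^k+1$ and $D=2^{e+k}$. The polynomial
\[
 B(x,y)=f(x+y)+f(x)+f(y)=\sum_jf_j(x)y^{2^j}
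\]
is symmetric and additive in each variable, and
$\Phi_f=B(x_1+x_3,x_1+x_2)$. Let $y$ be an indeterminate and $W$ the group
of roots of $B(\cdot,y)$, of order $D$. The Galois group over $\Fb(y)$ acts
linearly on $W$. By (R3), its orbits correspond to the components of $B=0$
other than $y=0$. Only the trivial orbits $\{0\}$ and $\{y\}$ are rational.
Interchanging $x$ and $y$ takes a nontrivial orbit $Y$ to a nontrivial orbit
$Y^\top$, and the function $x$ has degree $|Y^\top|$ on the curve $Y$.

The dual group $W^*$ consists of the roots $\alpha$ of $\Theta(\alpha,y)$,
where
\[
 \Theta(\alpha,x)=\sum_j\bigl(\alpha f_j(x)\bigr)^{2^{-j}} .
\]
The exponents of $x$ here are integral powers of two, the largest being
$N$. For $s\ge2$ the coefficient of $x^s$ is $A_{s+1}^*(\alpha)$. So (R2)
gives $W^*\cap\Fb=\{0\}$.

\begin{proposition}\label{prop:caseA}
If $N=d_0$, then $D=d_0$.
\end{proposition}

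\begin{proof}
Fix a valuation above $y=0$ and put $W_1=\{w\in W:|w|\le1\}$. This group
contains $y$. It has order $d_0$, because $B/y$ reduces to $f'(x)$.

Let $w\in W\setminus W_1$, $\rho\le1$ and $s=\|B(\cdot,y)\|_\rho\le|y|$.
Consider
\begin{equation}\label{eq:expand}
 B(w+u,y+v)=B(u,y)+B(w,v)+B(u,v)
\end{equation}
on the polydisc $|u|\le\rho$, $|v|\le s|w|^{-N}$. The term $f_j(w)v^{2^j}$
has norm at most $s^{2^j}$, with equality for $j=0$. Also $\|B(u,v)\|<s$,
because $|v|<|y|$. So the reduction is a polynomial in $u$ plus a nonzero
multiple of $v$, and is irreducible. Applying Lemma~\ref{lem:density}(i) as
$\rho$ increases to $1$, we see that $w+W_1$ lies in one orbit. By
Lemma~\ref{lem:cut}(ii), applied to the group generated by the Galois group
and the translations of $W$, the subgroup $W_1$ is Galois stable.

Call an orbit \emph{outer} if it is not contained in $W_1$. An outer orbit
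$Y$ is a union of cosets of $W_1$. Above $y=\infty$, one of $w,w+y$ has
absolute value at least $|y|$, so $|Y^\top|\ge|Y|/2\ge d_0/2$. The distinct
orbits $Y^\top$ and $\sigma Y^\top$ cannot both fit into
$W_1\setminus\{0,y\}$. Hence $Y^\top$ is outer. Outer components have no
affine point on $y=0$, and consequently they have none on $x=0$.

We claim that at every place there is $\rho$ with $\|B(\cdot,y)\|_\rho=1$
and $\{w\in W:|w|<\rho\}\subseteq W_1$. At $y=\kappa\ne0$ take $\rho=1$,
using (R3) and the previous paragraph. At $y=0$ take $\rho=|y|^{-1/N}$: for
$1<|u|<\rho$ the term $u^{d_0}y$ dominates $B(u,y)$. At $y=\infty$ take
$\rho=|y|^{-N}$, below which there is no nonzero root. By
Lemma~\ref{lem:dual}(i), the elements of $W_1^\perp$ have no poles. They are
constant, hence zero, and $W_1=W$.
\end{proof}

\begin{proposition}\label{prop:caseB}
We have $N=d_0$.
\end{proposition}

\begin{proof}
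Suppose that $N=2^\Delta d_0$ with $\Delta\ge1$, and let $i=\min J_N$. The
$d_j$ are powers of two, so $d_j\le2^{j-1}N$ for $j<i$. It follows that
there is exactly one break $\beta_1>N$, that $J_{\beta_1}=\{0,i\}$, and that
\[
 b:=-\omega(\beta_1)=\frac{2^i(N-d_0)}{2^i-1}.
\]
Fix a valuation above $y=\infty$ and write $\lg z=\log|z|/\log|y|$. The
leading form of $B$ is $c_e(x^{2^k}y+xy^{2^k})^{2^e}$. So $\lg w\le1$ on
$W$, and the residue of $w/y$ maps $W$ onto $\F_{2^k}$. By
Proposition~\ref{prop:divides} the kernel is $W'=\{w:\lg w\le0\}$, of order
$2^e$. Put
\[
 W_0=\{w:\lg w<-N\}=\{w:\lg w\le-\beta_1\},
\]
a group of order $2^i$. Let $\delta(w)$ be the proportion of $w+W_0$ which
lies in the orbit of $w$; thus $\delta(w+y)=\delta(w)$. We shall obtain
incompatible upper and lower bounds for $\delta$.

\emph{Step 1: some prime divides $i$ and $\Delta$ but not $k$.} Since
$E_{\beta_1}$ is additive in $x$, Lemma~\ref{lem:general} shows that
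\[
 x^{d_0(2^{i+\Delta}-1)}u^{2^i-1}=c_0/c_i
\]
has no solution in $\F$. With $s=\gcd(i,\Delta)$, the map
$x\mapsto x^{2^s-1}$ is therefore not bijective on $\F^*$. So
$\F\cap\F_{2^s}\ne\F_2$, and Proposition~\ref{prop:top} gives the assertion.
In particular $i,\Delta\ge2$ and $N-d_0<b<4N/3$.

\emph{Step 2: upper bounds.} By Lemma~\ref{lem:dual}(i), $\lg\alpha\le0$ on
$W_0^\perp$ and $\lg\alpha=b$ on the rest of $W^*$. Let $Z\ne\{0\}$ be an
orbit in $W^*$, and let $\theta$ be the proportion of $Z$ lying in
$W_0^\perp$. For $\alpha\in Z$ put
\[
 \lambda(\alpha)=A_{N+1}^*(\alpha)^{2^i}
 =\sum_{j\in J_N}(\alpha c_j)^{2^{i-j}} .
\]
This is nonzero because $\alpha$ is nonconstant, and
$|\lambda(\alpha)|\le\max(1,|\alpha|)$ at every place. If $\lg\alpha\le0$,
the equation $\Theta(\alpha,y)=0$ gives $\lg\lambda(\alpha)\le-2^{i-1}N$. At
a finite place where $|\alpha|>1$, the same equation gives
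$|\alpha f_0(y)|\le|\alpha|^{1/2}$, that is, $|\alpha|\le|f_0(y)|^{-2}$. The
product formula for $\prod_{\alpha\in Z}\lambda(\alpha)$ yields
$0\le b(1-\theta)-2^{i-1}N\theta+2d_0$. Hence
\[
 \theta\le\mu:=\frac{b+2d_0}{b+2^{i-1}N}
 =2^{1-i}\,\frac{1+2^{-\Delta}-2^{1-i-\Delta}}{1+2^{-i}-2^{1-i-\Delta}} .
\]
We have $\mu<\frac52\,2^{-i}$, and $\mu\le2^{1-i}$ if $i\le\Delta$. In
particular $\mu\le\frac12$.

Let $h\colon W\to\mathbb C$ be constant on orbits and have sum zero, and let
$h_0$ be its average over the cosets of $W_0$. The Fourier transform of $h$
is constant on the orbits in $W^*$ and vanishes at $0$. So Parseval's
identity gives $\sum|h_0|^2\le\mu\sum|h|^2$. For $h=1_Y-|Y|/D$ this reads
\begin{equation}\label{eq:average}
 \frac1{|Y|}\sum_{w\in Y}\delta(w)\le\mu+(1-\mu)\frac{|Y|}D .
\end{equation}
The nontrivial orbits fall into $\sigma$-cycles of length at least two, and
orbits in one cycle have equal size. So we may also choose $h$ to vanish on
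$\{0,y\}$ and to have modulus one elsewhere. This gives
\begin{equation}\label{eq:mono}
 \#\{w\in W:\delta(w)=1\}<\mu D .
\end{equation}

\emph{Step 3: lower bounds.} For $w\in W'$ put
$\nu_j=2^{-j}(b+\lg f_j(w))$, so that $\nu_j\le2^{-j}b$. For $w\in W$ put
$m(w)=f_0(w)+(w/y)^Nf_0(y)$, an additive function of $w$. We prove the
following.
\begin{enumerate}
\item[(a)] If $w\in W'$, $\nu_0>0$ and $\nu_0>\nu_j$ for all $j\ge1$, then
$\delta(w)=1$.
\item[(b)] If $w\in W'$ and $\max(\nu_0,\nu_1)>b/4$, then
$\delta(w)\ge\frac12$.
\item[(c)] If $w\in W$ and $\lg m(w)>(N-b)/2$, then $\delta(w)=1$.
\end{enumerate}

For (a) and (b) let $\nu=\max\nu_j>0$. On the polydisc $\lg u\le-\beta_1$,
$\lg v\le-\nu$, the reduction of \eqref{eq:expand} is
\[
 c_0u+c_iu^{2^i}+\sum_{\nu_j=\nu}\gamma_jv^{2^j},\qquad\gamma_j\ne0 .
\]
It defines a smooth algebraic group, with one component in case (a) and at
most two in case (b). The components meet $v=0$ in equally many points,
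and these points correspond to the elements of $w+W_0$. The reduction of
the component of $B=0$ through $(w,y)$ contains the identity component.
This proves (a) and (b).

For (c) let $\alpha\in W^*\setminus W_0^\perp$. In
$\Theta(\alpha,w)=\Theta(\alpha,w)+(w/y)^N\Theta(\alpha,y)$ the terms with
exponent $N$ cancel. The terms with $j=0$ add up to $\alpha m(w)$, and the
others have $\lg$ at most $(b+N)/2$. So $\lg\Theta(\alpha,w)>(b+N)/2$.
Choose a rational number $\beta$, not a break, with
$N/2<\beta<\min(N,(b+N)/2)$. Consider the polydisc $\lg u\le-\beta$,
$|v|\le|\Theta(\alpha,w)|^{-1}$. On it \eqref{eq:expand} reduces to a power
of $u$. By \eqref{eq:adjoint},
\[
 \alpha B(w+u,y+v)=U^2+U+G,\qquad G=\Theta(\alpha,w)v+\alpha B(u,v),
\]
where $U(u,0)=\langle\alpha,u\rangle$ for $u\in W$. Since $b<3\beta$, we
have $\|\alpha B(u,v)\|<1$. So $\bar G$ is a multiple of $v$, and
Lemma~\ref{lem:density}(ii) applies. For every orbit $Y$ it gives
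\[
 \sum_{u\in W,\ \lg u<-\beta}1_Y(w+u)(-1)^{\langle\alpha,u\rangle}=0 .
\]
This holds for every character which is nontrivial on $W_0$. Hence $1_Y$ is
constant on $w+W_0$, which proves (c).

\emph{Step 4: counting zeros.} Let $\Lambda\ne0$ be additive and $Y$ a
nontrivial orbit. Counting the zeros of $\Lambda(x)$ on the curve $Y$ gives
\begin{equation}\label{eq:zeros}
 \sum_{w\in Y\cap W'}-\lg\Lambda(w)\le|Y^\top|\deg\Lambda .
\end{equation}
Hence $\sum-\lg f_0(w)<Dd_0=2^e\cdot2^kd_0$, the sum being over the $2^e-1$
nonzero elements of $W'$. As $f_0$ is a square, a nonzero element of $W_0$
contributes more than $2N$. Therefore
\begin{equation}\label{eq:large}
 \text{if $k\le\Delta$, then $\lg f_0(w)>-2^kd_0$ for some $w\in W'$.}
\end{equation}

\emph{Step 5: reduction to $k=1$, $\Delta=2$, $i\ge4$.} The elements which
fail the hypothesis of (c) form a subgroup. If it is proper, then
$\delta=1$ on at least half of $W$, against \eqref{eq:mono}. So no element
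satisfies that hypothesis.

If $k\nmid\Delta$, take $w$ such that the residue of $w/y$ is not in
$\F_{2^\Delta}$. Then $\lg m(w)=d_0>(N-b)/2$, a contradiction. So
$k\mid\Delta$. By Step 1, $\Delta\ge2k$ and $i\ne k$.

If $i<k$, then $\Delta\ge i+k+1$, and
$b-N=(N-2^id_0)/(2^i-1)\ge2^{k+1}d_0$. The element in \eqref{eq:large} then
has $\lg m(w)=\lg f_0(w)>(N-b)/2$, again a contradiction. So $i>k$. Either
$i=k+1\le\Delta$ or $i\ge k+2$, and in both cases $\mu\le2^{-k}$.

Suppose that $b\ge2^{k+1}d_0$. By \eqref{eq:large}, the subgroup of $W'$
defined by $\lg f_0(w)\le-b/2$ is proper, and (a) applies outside it. So
$\delta=1$ on at least half of $W'\cup(W'+y)$, that is, on at least
$2^{-k}D$ elements. This contradicts \eqref{eq:mono}. Now $b\ge2^{k+1}d_0$
holds if $\Delta\ge k+2$, and also if $\Delta=i=2$. There remains only the
case $k=1$, $\Delta=2$, with $i\ge4$ even.

\emph{Step 6: the remaining case.} Here $b>3d_0$, $\mu<5/32$,
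$D\ge2^iN\ge128$ and $W=W'\cup(W'+y)$. The polynomial
$\Lambda=\gcd(f_0,f_1^2)$ is additive.

Suppose that $\deg\Lambda=d_0$. Then $2\lg f_1(w)\le\lg f_0(w)$ on $W'$, so
(a) applies whenever $\lg f_0(w)>-2b/3$. By \eqref{eq:large} this covers at
least half of $W'$, against \eqref{eq:mono}.

Suppose that $\deg\Lambda=d_0/2$. If the roots of $\Lambda$ have index two
among the roots of $f_0$, then $\sigma+1$ is not surjective on the latter.
So $f_0=f'$ has a root $\kappa\in\F^*$, and the line $y=x+\kappa$
contradicts Lemma~\ref{lem:derivative}. Otherwise $f_0$ and $f_1$ vanish at
$0$ to orders $4s$ and $s$, for some $s\ge1$. Then $B(u,1/T)$ is injective on
$|u|\le|T|^{-3s}$, with increment $\gamma u+\gamma'u^2$, where
$\gamma\gamma'\ne0$. This contradicts Lemma~\ref{lem:lift}.

Thus $\deg\Lambda\le d_0/4$. Let $V$ be the subgroup of $W'$ defined by
$\lg\Lambda(w)\le-3b/4$. As $\Lambda$ lies in the ideal generated by $f_0$
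and $f_1^2$, statement (b) gives $\delta\ge\frac12$ outside $V\cup(V+y)$. By
\eqref{eq:zeros},
\begin{equation}\label{eq:ninth}
 |Y\cap V|\le|Y^\top|/9
\end{equation}
for every nontrivial orbit. So $|V|\le1+(D-2)/9<D/8$, whence $|V|\le D/16$.
The average of $\delta$ on $W$ is therefore at least $7/16$. Since
$\mu+(1-\mu)/3<7/16$, some orbit has more than $D/3$ elements by
\eqref{eq:average}. Its $\sigma$-cycle has length two and covers more than
two thirds of $W$.

Choose the extension of $\sigma$ to preserve the valuation. It then
stabilises $W_0\setminus\{0\}$, which has odd cardinality and does not
contain $y$. So some nontrivial orbit lies in a $\sigma$-cycle of odd
length. Let $Y$ be a largest such orbit; then $|Y|<D/9$. The orbits
$Y^\top$ and $(Y+y)^\top$ also lie in odd cycles. By \eqref{eq:ninth}, at
most $2/9$ of $Y$ lies in $V\cup(V+y)$. Now \eqref{eq:average} gives
$7/18\le5/32+1/9$, which is false.
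\end{proof}

The last lemma of this section uses the comparison of homogeneous parts
introduced in \cite{AMR} and developed as the degree-gap method in
\cite{AJD25,AJD26}. It falls within the Gold degree case of \cite{AJD25};
we include a short proof in the form needed here.

\begin{lemma}\label{lem:gap}
Let $h\in\F[x]$ be quadratic of degree $q+1$, where $q=2^k$. If $X_h$ has
no nontrivial rational component, then $h$ is a monomial.
\end{lemma}

\begin{proof}
Put $\phi=\bigl(h(x+y)+h(x)+h(y)\bigr)/\bigl(xy(x+y)\bigr)$. Its leading
form is a multiple of $\prod_{\zeta\in\F_q\setminus\F_2}(x+\zeta y)$, which
is squarefree. So $\sigma^k$ fixes every irreducible factor of $\phi$, while
$\sigma$ fixes none.

Suppose that $h$ has a second largest exponent $s$. Then $s\le3q/4$, and
$\gamma=q+1-s>q/4$. Complementary factors of $\phi$ have coprime leading
forms. Comparing homogeneous parts therefore shows that, in each factor,
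the non-leading terms have degree at least $\gamma$ below the leading form.
So there are at most three non-homogeneous irreducible factors. They form
one $\sigma$-cycle, of length $l\in\{2,3\}$, with $l\mid k$ and
$l\gamma\le q-2$. Thus $s=q/2+r$, where $r$ is a power of two and
$2\le r\le q/4$.

Write $\phi=H_0\prod_{i=1}^l(H_i+p_i)$, where the $H_i$ are forms,
$\deg H_i=n_1$ and $\deg p_i=n_1-\gamma$ for $i\ge1$. As $l(n_1-\gamma)<n_1$,
the leading form of $H_0\prod p_i$ is a homogeneous part of $\phi$. Hence
$q+1-l\gamma$ is an exponent of $h$, and has binary weight two.

If $l=3$, then $r=q/4$ and this exponent is $q/4-2$. So $k=5$, against
$l\mid k$. If $l=2$, the exponent is $2r-1$. So $r=2$, and $H_0,p_1,p_2$ are
constants. Then $A=x(x+1)p_2H_1(x,1)$ satisfies
\[
 A^2+c(x^{q/2}+x^2)A=c'(x^q+x)(x^2+x),\qquad cc'\ne0 .
\]
Differentiating shows that $x^{q/2}+x^2$ divides $x^q+x^2$. Thus $k-2$
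divides $k-1$, and $k=3$, against $l\mid k$.
\end{proof}

\section{Rigidity in the Kasami--Welch case}\label{sec:kasami}

Let $g=q^2-q+1$ with $q=2^k\ge4$, so that $D=2^eq(q-1)$. We may assume that
$f$ is monic. For $\zeta\in\F_q\setminus\F_2$, let $\Kas_\zeta$ be the
projective curve parametrised by
\begin{equation}\label{eq:kasami}
 (x_1:x_2:x_3:x_4)=\bigl(z^{q+1}:1:(\zeta z+\zeta+1)^{q+1}:
 ((\zeta+1)z+\zeta)^{q+1}\bigr).
\end{equation}
Since $(q+1)g=q^3+1$, expansion gives $\sum x_i=\sum x_i^g=0$. A point with
$x_2\ne0$ determines $z^{q+1}$ and $z+z^q$, so it has at most two preimages,
and the parametrisation is birational. Thus $\Kas_\zeta$ has degree $q+1$.
The curves are distinguished by their points with $x_1=0$. As
$(q-2)(q+1)=g-3$, their cones are all the nontrivial components of
$X_{x^g}$. This recovers the factorisation of Janwa and Wilson \cite{JW}.

\begin{lemma}\label{lem:nocoincidence}
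Let $\beta>-1$ be a rational number with $\omega=\omega(\beta)\ne0$, and put
\[
 p_\alpha(x)=\gamma x^\beta+\sum_{j\in J_\beta}(\alpha c_jx^{d_j})^{2^{-j}} .
\]
Here $\gamma\in\Fb$, and $\gamma=0$ unless $\beta$ is a positive integer and
$\omega>0$. Let $(\xi_i)$ be coordinates of a generic point of $\Kas_\zeta$
in an algebraically closed extension of $\Fb$. For every $\alpha$ in that
field with $(\alpha,\gamma)\ne(0,0)$, the four values $p_\alpha(\xi_i)$ are
not all equal.
\end{lemma}

\begin{proof}
This is clear if $\alpha=0$. Otherwise, since
$d_j/2^j=\beta+\omega/2^j$, we can rescale $(\xi_i)$ to make $\alpha=1$. Let
$\nu$ be the least exponent of $p=p_1$. Exponents and multiplicities are
taken in $\mathbb Z[1/2]$.

Every nonzero root of $p$ has multiplicity $2^\tau$, where
$\tau=v_2(\omega)-\max J_\beta$. If $v_2(\beta)\ge\tau$, all exponents are
positive multiples of $2^\tau$, so $2^\tau\le\nu$. Otherwise all exponents
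have the same $2$-adic valuation. The largest one is $d_j/2^j$ for a vertex
$j$, and its odd part divides $q-1$ by Proposition~\ref{prop:divides}. So it
is at most $(q-1)\nu$. In both cases the nonzero roots have multiplicity at
most $(q-1)\nu$.

Suppose that the $p(\xi_i)$ are equal. Then the $\xi_i$ and the parameter
$z$ are functions on a curve over $\Fb$. Take a place where $\ord z=s>0$, so
that $\ord(\xi_1/\xi_2)=(q+1)s$. The equation $p(\xi_1)=p(\xi_2)$ excludes a
zero or a pole of $\xi_2$. Hence the common value has order $(q+1)s\nu$. But
$\xi_3/\xi_2$ differs from a nonzero constant by a function of order
exactly $s$. So one of $\xi_2,\xi_3$ differs from its nonzero value at the
place by a function of order at most $s$. The common value therefore has
order at most $(q-1)s\nu$, a contradiction.
\end{proof}

Embed $\Fb(a,t)$ in a complete algebraically closed field $\KK$, so that
$|a|>1$, $|t|=|a|^d$ and the residue of $t/a^d$ is transcendental over
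$\Fb$. The polynomial $F_a(ax)/a^d$ reduces to $R^{2^e}$, where
\[
 R(x)=(x+1)^g+x^g,\qquad
 R'(x)=\prod_{\xi\in\F_q\setminus\F_2}(x+\xi)^q .
\]
As $\deg R^{2^e}=D$, the residues of $x/a$ divide $\Omega$ into $q(q-1)$
\emph{clusters} of size $2^e$. The decomposition group is transitive on
$\Omega$, and acts on the clusters as the monodromy group of $R$. We extend
$\sigma$ so that it preserves the valuation. For a cluster $C$ put
$\widetilde C=C\cup(C+a)$.

\begin{lemma}\label{lem:cluster}
If $C$ is a cluster and $x\in\Omega\setminus\widetilde C$, then
$\{x\}\times C$ has one colour.
\end{lemma}

\begin{proof}
Let $y\in C$ and $(x_i)=(x,x+a,y,y+a)$. The residues $\xi_i$ of $x_i/a$ are
coordinates of a generic point of some $\Kas_\zeta$. Let $\DD_\beta$ be the
polydisc $\sum u_i=0$, $|u_i|\le|a|^{-\beta}$, and let $\ell$ be the axis
$u_1=u_2=0$. By \eqref{eq:edge}, $\Phi=\sum f(x_i+u_i)$ has reduction
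$\sum E_\beta(\xi_i,u_i)$ on $\DD_\beta$, and this is nonzero on $\ell$. The
zeros of $\Phi$ on $\ell$ with $|u_3|<|a|$ correspond to the elements of
$C$. Let $P$ be the equation of the colour of $(x,y)$. It suffices to show,
for each rational number $\beta>-1$, that $P$ accounts for the same
proportion of the zeros in every residue class of $\ell\cap\DD_\beta$.

If $\beta\ne N$, the zero set of $\bar\Phi$ is irreducible by
\eqref{eq:adjoint}, Lemma~\ref{lem:dual}(ii) and
Lemma~\ref{lem:nocoincidence} with $\gamma=0$. So
Lemma~\ref{lem:density}(i) applies.

For $\beta=N$ the reduction on $\ell$ is
$A_{N+1}\bigl((\xi_3^N+\xi_4^N)u_3\bigr)$. The nontrivial characters of its
group of roots come from the nonzero roots $\alpha_0\in\Fb$ of $A_{N+1}^*$.
Fix one. By \eqref{eq:adjoint},
\[
 \alpha_0f=U_0^2+U_0+h,\qquad h=\sum_mA_m^*(\alpha_0)x^m .
\]
By (R2), $h$ is nonzero; let $\gamma x^{N'+1}$ be its leading term, so that
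$0<N'<N$. Then $\alpha_0\Phi=U^2+U+G$, where
\[
 U=\sum\bigl(U_0(x_i+u_i)+U_0(x_i)\bigr),\qquad
 G=\sum\bigl(h(x_i+u_i)+h(x_i)\bigr).
\]
On $\DD_{N'}$ we have $\|G\|=1$ and $\bar G=\gamma\sum\xi_i^{N'}u_i$.
Suppose that $\alpha\bar\Phi+\epsilon(z^2+z+\bar G)$ has the form $V^2+V$
with $V$ additive. Then $\epsilon\in\F_2$, and
Lemma~\ref{lem:nocoincidence} with $\beta=N'$ gives $\alpha=\epsilon=0$. So
Lemma~\ref{lem:density}(ii) applies on $\DD_{N'}$.

The resulting factors $P_0,P_1$ have equally many zeros on $\ell$ in the
open polydisc. By Lemma~\ref{lem:density}(i) for $N'<\beta<N$, they also
have equally many zeros on $\ell\cap\DD_N$. At these zeros $P_0$ and $P_1$
are distinguished by the residue of $U$, which is the pairing with
$\alpha_0$. Thus the number of zeros of $P$ in a residue class, as a
function on the group of roots, is orthogonal to every nontrivial
character. It is constant, as required.
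\end{proof}

\begin{proposition}\label{prop:kasami-odd}
We have $e=0$.
\end{proposition}

\begin{proof}
We first show that $\widetilde C$ is a block of $M$. Otherwise there is a
translate $C'$ of a cluster which meets $C$ and has
$\widetilde C'\ne\widetilde C$. Take $y\in C'\setminus\widetilde C$ and
$z\in C\cap C'$, and put $C_1=C\setminus\widetilde C'\ne\varnothing$. By
Lemma~\ref{lem:cluster}, $C\times\{y\}$ has one nontrivial colour $Y$, and
$C_1\times(C\cap C')$ has the same colour. Likewise
$C_1\times(C\cap(C'+a))$ has the colour $Y'$ of $C\times\{y+a\}$.

Suppose that there is $z'\in C\cap(C'+a)$. The colour $Y$ contains all pairs
of clusters lying on one curve $\Kas_\zeta$. So at least
$(q+1)2^e>4\cdot2^e$ elements $x$ have $(x,y)$ of colour $Y$, and we can
choose one outside $\widetilde C\cup\widetilde C'$. The pairs $(x,y)$,
$(x,z)$, $(x,z')$ and $(x,y+a)$ then have equal colours, so $Y'=Y$. In every
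case $C_1\times(C\setminus C_1)$ has colour $Y$, against
Lemma~\ref{lem:cut}(i).

The block gives a decomposition $F_a(ax)/a^d=H(P(x))$. Taking $P$ monic with
$P(0)=0$, we see that it has integral coefficients and reduces to
$(x^2+x)^{2^e}$. So $H$ has integral coefficients and reduces to the
polynomial $R_0\in\F_2[x]$ with $R=R_0(x^2+x)$. Hence
$\deg H'\ge\deg R_0'=q(q-2)/2$, and
\[
 d_0>\deg_xF_a'\ge2^eq(q-2)>D/2 .
\]
Proposition~\ref{prop:divides} gives $d_0=D$, and
Proposition~\ref{prop:odd} gives $e=0$.
\end{proof}

\begin{proposition}\label{prop:kasami}
Up to an affine summand, $f=(x+c)^g$ with $c\in\F_{2^n}$.
\end{proposition}

\begin{proof}
\emph{Step 1: $f^{[m]}=0$ if $0<m\le q$ and $m$ is not a power of two.}
Suppose not. We have $\deg f^{[m]}<g-m$ for these $m$, whereas
$\deg f^{[q+1]}=g-q-1$. Take the largest radius $\rho$ at which one of the
terms $f^{[m]}(T)u^m$ has the same norm as $f^{[q+1]}(T)u^{q+1}$. Then
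$\rho<|T|$, and the non-affine part of $f(T+u)$ reduces on $|u|\le\rho$ to a
polynomial $h\in\F[u]$ of degree $q+1$. It is not a monomial, and it is
quadratic by \eqref{eq:lucas}. By Lemma~\ref{lem:gap}, $X_h$ has a
nontrivial rational component. As $\Phi_h$ is squarefree, this component
contains a smooth $\F$-point of $X_h$ with distinct coordinates. Hensel's
lemma lifts it to $X_f(K)$, a contradiction. Hence
\[
 f=\sum_{j<k}x^{2^j}p_j(x)^q+p_k(x)^q,\qquad f'=p_0^q,\qquad\deg p_0=q-1 .
\]
For each $\xi\in\F_q\setminus\F_2$, the polynomial $F_a'$ has exactly one
root $x_\xi=a(\xi+o(1))$, of multiplicity $q$, and it has no other roots.

\emph{Step 2: a bound on intersections.} For $\xi\in\F_q\setminus\F_2$, the
polynomial $R+1$ vanishes at $\xi$ to order $q+1$. So $R(x)=R(y)$ has an
ordinary point of multiplicity $q+1$ at $(\xi,\xi')$ for all such
$\xi,\xi'$. Its branches are transversal to the line $x=\xi$, and those other
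than the diagonal are transversal to the diagonal when $\xi=\xi'$. Each
$\Kas_\zeta$ has at most two of the branches. A nontrivial component of
$X_f$ is not rational, so its leading form involves at most $(q-2)/2$ of the
$\Kas_\zeta$. Regard it as a part of the curve $F_a(x)=F_a(y)$ over $\KK$.
Within the residue class of $(a\xi,a\xi')$, it then meets a line
$x=\text{const}$, or the diagonal, with multiplicity at most $q-2$.

\emph{Step 3: the critical points of $F_a$.} Suppose that $F_a$ has
ramification index $m\le q$ at $x_\xi$. Then $m\ge2$ is a power of two. For
$0<l<m$, the polynomial $F_a^{[l]}$ is a $q$-th power vanishing at $x_\xi$.
So, with $x=x_\xi+u$,
\[
 \bigl(F_a(x+w)+F_a(x)\bigr)/w=u^q\cdot\text{unit}+w^{m-1}\cdot\text{unit}.
\]
As $q$ and $m-1$ are coprime, this is a single branch. It meets the diagonal
with multiplicity $q$, against Step 2. Thus the index is $q+1$.

Suppose next that $F_a(x_\xi)\ne F_a(x_{\xi'})$. Since $R(\xi)=R(\xi')$,
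there is a noncritical $x$ in the residue class of $x_\xi$ with
$F_a(x)=F_a(x_{\xi'})$. The curve is smooth at $(x,x_{\xi'})$ and meets the
vertical line there with multiplicity $q+1$, against Step 2. So all
critical values of $F_a$ are equal.

\emph{Step 4: a differential identity.} By Step 3, $f^{[m]}(x)=f^{[m]}(y)$
at the points $(x_\xi,x_\xi+a)$ for $1\le m\le q$. These points include a
generic point of every nondiagonal component of $p_0(x)=p_0(y)$. So each of
these $f^{[m]}$ is a polynomial in $p_0$. Write $f^{[q]}=\psi(p_0)$. Its
derivative is $(f')^{[q]}=(p_0')^q$, whence
\[
 \psi'(p_0)=(p_0')^{q-1},\qquad\deg\psi'=q-2 .
\]
Take a root of $\psi'$ of multiplicity $s$, and a preimage at which $p_0$
has ramification index $r$ and $p_0'$ has order $r'\ge r-1$. Then
$sr=(q-1)r'$. So $r\ge2$ and $s\ge(q-1)/2$. There is therefore only one
root, $s=q-2$, and $q-1$ divides $r$. Thus $p_0=(x+c)^{q-1}+c'$, and
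$c\in\F_{2^n}$ by comparison of coefficients.

Translate $x$ so that $c=0$. For $0<j<k$ we have
$p_j^q=f^{[2^j]}\in\Fb[x^{q-1}]$ and $\deg p_j<q-1$, so $p_j$ is constant.
Similarly $f^{[q]}=x^{(q-1)^2}+(p_k')^q$ shows that $p_k'$ is constant. Up
to an affine summand, $f=x^g+p(x)^{2q}$ with $\deg p<q/2$. Now $x_\xi=a\xi$.
By Step 3, $p(x+a)+p(x)$ takes the same value at these $q-2$ points. Its
degree is less than $q-2$, so it is constant, and $p$ is affine.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proposition}\label{prop:classification}
A non-affine $f\in\F_{2^n}[x]$ which satisfies \eqref{eq:H} has the form
\eqref{eq:form}.
\end{proposition}

\begin{proof}
Let $\tilde f$ be the reduced polynomial of Lemma~\ref{lem:reduce}. By
Proposition~\ref{prop:top}, the odd part $g$ of its degree is a Gold or
Kasami--Welch number with $\gcd(k,n)=1$. In the Gold case $\tilde f$ is
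quadratic by Proposition~\ref{prop:quadratic}. It has odd degree by
Propositions~\ref{prop:caseB}, \ref{prop:caseA} and~\ref{prop:odd}, and it
is a monomial by Lemma~\ref{lem:gap}. In the Kasami--Welch case
Proposition~\ref{prop:kasami} applies. Absorbing the leading coefficient
into $L_1$, we obtain the identity \eqref{eq:form}.

A root $\kappa\in\F^*$ of $L_2$ would make $F_\kappa$ constant, so $L_2$
permutes $\F$. Suppose that $L_1$ has a root $\gamma\in\F^*$. The form
$\Phi_{x^g}$ has the simple factor $x_1+x_2$, so the surface
$\Phi_{x^g}=\gamma$ is absolutely irreducible by Eisenstein's criterion. It
has an $\F$-point, whose coordinates are necessarily distinct. This
contradicts Lemma~\ref{lem:apn}. So $L_1$ and $L_2$ permute $\F_{2^n}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:quant}]
An affine polynomial is not APN on a field with more than two elements. Let
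$f$ be non-affine of degree $d$, and suppose that $X_f$ has a nontrivial
component of degree $s\le d-3$ defined over $\F_Q$. By the estimate of
Cafure and Matera \cite[Theorem~5.2]{CM}, this absolutely irreducible
surface has at least
\[
 Q^2-(s-1)(s-2)Q^{3/2}-5s^{13/3}Q
\]
points over $\F_Q$. At most $3sQ$ of them lie on the trivial planes. If
$Q\ge8d^{13/3}$, at least $Q^2(1-8^{-1/2}-5/8)>0$ points remain, so $f$ is
not APN on $\F_Q$. Hence \eqref{eq:H} holds both for an exceptional APN
polynomial and under the hypotheses of Theorem~\ref{thm:quant}.
Proposition~\ref{prop:classification} gives \eqref{eq:form}.

Conversely, let $f$ have the form \eqref{eq:form}. For every large prime
$r$ we have $\gcd(k,nr)=1$, and $L_1,L_2$ have no nonzero root in
$\F_{2^{nr}}$. So $f$ is APN on $\F_{2^{nr}}$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

The size of the field enters Theorem~\ref{thm:quant} only through the point
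count; Proposition~\ref{prop:classification} holds for all $n$ and $d$. The
exponent $13/3$ cannot be lowered below $2$. Indeed, the Welch monomial
$x^{2^m+3}$ is APN on $\F_{2^{2m+1}}$, and for $m\ge2$ it is not of the form
\eqref{eq:form}. Does a condition $2^n\ge cd^2$, with an absolute constant
$c$, suffice?

A second problem is to classify the rational functions which are APN on
infinitely many extensions. The function $1/x$, extended by zero, is an
example on the fields of odd degree. The local lemmas of
Section~\ref{sec:local} are available at each pole, but
Section~\ref{sec:gold} uses the total ramification of a polynomial at
infinity.

Finally, the classification of finite simple groups is used only in Step~1
of Proposition~\ref{prop:quadratic}. It would be of interest to prove that
proposition without it.

\begin{thebibliography}{99}

\bibitem{AJD25} C. Agrinsoni, H. Janwa and M. Delgado, \emph{Resolution of
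the exceptional APN conjecture in the Gold degree case}, Des. Codes
Cryptogr. (2025).

\bibitem{AJD26} C. Agrinsoni, H. Janwa and M. Delgado, \emph{A new
criterion for the absolute irreducibility of multivariate polynomials over
finite fields}, arXiv:2602.01583.

\bibitem{AMR} Y. Aubry, G. McGuire and F. Rodier, \emph{A few more
functions that are not APN infinitely often}, Contemp. Math. \textbf{518}
(2010), 23--31.

\bibitem{BG} D. Bartoli and A. Giannoni, \emph{The weak cylinder conjecture
for polynomial graphs of bounded degree}, arXiv:2610.16803.

\bibitem{CM} A. Cafure and G. Matera, \emph{Improved explicit estimates on
the number of solutions of equations over a finite field}, Finite Fields
Appl. \textbf{12} (2006), 155--185.

\bibitem{Caullery20} F. Caullery, \emph{Polynomial functions of degree 20
which are APN infinitely often}, arXiv:1212.4638.

\bibitem{Caullery} F. Caullery, \emph{A new large class of functions not
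APN infinitely often}, arXiv:1309.7776.

\bibitem{DJGold} M. Delgado and H. Janwa, \emph{Progress towards the
conjecture on APN functions and absolutely irreducible polynomials},
arXiv:1602.02576.

\bibitem{DJKasami} M. Delgado and H. Janwa, \emph{On the absolute
irreducibility of hyperplane sections of generalized Fermat varieties in
$\mathbb P^3$ and the conjecture on exceptional APN functions: the
Kasami--Welch degree case}, arXiv:1612.05997.

\bibitem{FGS} M. D. Fried, R. Guralnick and J. Saxl, \emph{Schur covers and
Carlitz's conjecture}, Israel J. Math. \textbf{82} (1993), 157--225.

\bibitem{Gallai} T. Gallai, \emph{Transitiv orientierbare Graphen}, Acta
Math. Acad. Sci. Hungar. \textbf{18} (1967), 25--66.

\bibitem{Guralnick} R. M. Guralnick, \emph{Subgroups of prime power index
in a simple group}, J. Algebra \textbf{81} (1983), 304--311.

\bibitem{HM} F. Hernando and G. McGuire, \emph{Proof of a conjecture on the
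sequence of exceptional numbers, classifying cyclic codes and APN
functions}, J. Algebra \textbf{343} (2011), 78--92.

\bibitem{JMW} H. Janwa, G. McGuire and R. M. Wilson,
\emph{Double-error-correcting cyclic codes and absolutely irreducible
polynomials over $\mathrm{GF}(2)$}, J. Algebra \textbf{178} (1995),
665--676.

\bibitem{JW} H. Janwa and R. M. Wilson, \emph{Hyperplane sections of Fermat
varieties in $\mathbb P^3$ in char.~2 and some applications to cyclic
codes}, Lecture Notes in Comput. Sci. \textbf{673} (1993), 180--194.

\bibitem{Jedlicka} D. Jedlicka, \emph{APN monomials over $\mathrm{GF}(2^n)$
for infinitely many $n$}, Finite Fields Appl. \textbf{13} (2007),
1006--1028.

\bibitem{Katz} N. M. Katz, \emph{Gauss sums, Kloosterman sums, and
monodromy groups}, Ann. of Math. Stud. 116, Princeton Univ. Press, 1988.

\bibitem{Kuhlmann} F.-V. Kuhlmann, \emph{Maps on ultrametric spaces,
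Hensel's lemma, and differential equations over valued fields}, Comm.
Algebra \textbf{39} (2011), 1730--1776.

\bibitem{Poonen} B. Poonen, \emph{Fractional power series and pairings on
Drinfeld modules}, J. Amer. Math. Soc. \textbf{9} (1996), 783--812.

\bibitem{Rodier} F. Rodier, \emph{Functions of degree $4e$ that are not APN
infinitely often}, Cryptogr. Commun. \textbf{3} (2011), 227--240.

\bibitem{RodierK} F. Rodier, \emph{Some more functions that are not APN
infinitely often. The case of Kasami exponents}, arXiv:1101.6033.

\bibitem{Zieve} M. E. Zieve, \emph{Planar functions and perfect nonlinear
monomials over finite fields}, arXiv:1301.5004.

\end{thebibliography}

\end{document}
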